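# Simulating lattice Hamiltonians with O(nT) gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a time-independent, finite-range Hamiltonian on $n$ lattice sites can be simulated for time $T$ with error $\varepsilon$ by $O(nT)$ nearest-neighbour Clifford+T gates, once $n$ and $T$ exceed a fixed power of $\log(nT/\varepsilon)$. The constant does not depend on the precision. The bound is optimal for times up to the side length of the lattice. A variant has depth $T\cdot 2^{O(\log^*(nT/\varepsilon))}$. The method is multiadaptive time stepping: a scheme and its own residual are run with different time steps, and the construction is then iterated.

## 1. Introduction

Fix the dimension $D$ and the number of qubits per site. All constants may depend on these. The lattice is a cube of $n\ge2$ sites in $\mathbb Z_{>0}^D$, and
$$H=\sum_x h_x,\qquad h_x=h_x^\dagger,\qquad \|h_x\|\le 1,$$
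where $h_x$ acts on a cube $x+\{0,1\}^D$ of the lattice. Every bounded finite-range Hamiltonian has this form after grouping sites and rescaling time.

A *local circuit* is a unitary circuit of Hadamard, CNOT and $\mathrm{diag}(1,e^{\pm i\pi/4})$ gates (Clifford+T). It has $O(1)$ qubits per site, and each gate acts within a site or on two adjacent sites. A circuit $V$ *simulates $H$ for time $T$ with error $\varepsilon$* if
$$\|V(\psi\otimes|0\rangle)-e^{-iTH}\psi\otimes|0\rangle\|\le\varepsilon$$
for all unit vectors $\psi$. Throughout, $T\ge1$, $\varepsilon\le1/2$ and $\mu=\log(nT/\varepsilon)$.

### Previous results

Haah, Hastings, Kothari and Low [2] observed that one might expect $O(nT)$ gates and depth $O(T)$, since these are the resources Nature uses. The following constructions exceed this by an unbounded factor, even with arbitrary two-qubit gates.

| Construction | Gates$/nT$ and depth$/T$ |
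|---|---|
| Childs and Su [4] | $O((nT/\varepsilon)^{\alpha})$ for any fixed $\alpha>0$ |
| Haah, Hastings, Kothari and Low [2] | $\mu^{O(1)}$ |
| Murota, Dai and Koczor [5], without ancillas | $\mu^{2+o(1)}$ |
| Shen, Wu, Yao, Yuan and Zhang [3] | $O(\mu)$ |

A note reported in [6, §10.19.7] lowers the depth further, using a corrected product formula on boxes of side $O(\mu\log\mu)$. I have not been able to consult its precise bound. To my knowledge, no earlier construction has bounded overhead.

Compiling to a finite gate set normally costs another logarithm. Zhang, Tan, Kothari, Gosset and Gidney [7] avoid it for inverse-polynomial error by using adaptive measurements. At constant time, depth $\Omega(\log n/\log\log n)$ is necessary [3], so a depth bound linear in $T$ must have an additive term.

### New results

**Theorem 1.** There is a constant $c$ such that every $H$ can be simulated for time $T$ with error $\varepsilon$

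- **(a)** by a local circuit with $O\big((n+\mu^c)(T+\mu^c)\big)$ gates;
- **(b)** by a local circuit of depth $2^{O(\log^*\mu)}(T+\mu^c)$.

Both circuits live on a cube of $O(n+\mu^c)$ sites containing the lattice. In particular, **$O(nT)$ gates suffice whenever $n,T\ge\mu^c$.**

Here $\log^*$ is the iterated logarithm, taken to be at least 1. A standard entanglement argument gives the matching lower bound.

**Theorem 2.** For $4\le T\le n^{1/D}$, some $H$ requires $\Omega(nT)$ nearest-neighbour gates and depth $\Omega(T)$ at error $1/2$. This holds even with arbitrary two-qubit gates and any number of ancillas.

Thus the nearest-neighbour gate complexity is $\Theta(nT)$ for $\mu^c\le T\le n^{1/D}$. This includes $T=n^{1/D}$ with any inverse-polynomial error.

The constants are very large, and for short times the bound of [3] is better. The proof uses time independence. Parts (a) and (b) use different circuits, and I do not prove that the factor $2^{O(\log^*\mu)}$ in the depth can be removed.

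### The idea

Logg's multiadaptive Galerkin method [1] gives each component its own time step and synchronizes the components only at the ends of *time slabs*. Its error analysis inserts an interpolant of the exact solution into the scheme and pairs the residual with a discrete dual solution. For circuits, this error representation is
$$v_m\cdots v_1P-u_m\cdots u_1P=\sum_{j=1}^m v_m\cdots v_{j+1}\,(v_j-u_j)P\,u_{j-1}\cdots u_1. \tag{1}$$
Here the $u_j$ are exact steps and the $v_j$ are steps of the scheme. The projector $P$ onto clean ancillas commutes with the $u_j$. The discrete dual solution with final value $\psi$ is $(v_m\cdots v_{j+1})^\dagger\psi$.

We treat the scheme and its residual as two components. The scheme is cheap and runs at every step. The residual is expensive but tiny, and gets a much coarser time grid. Different branches of a superposition keep different clocks, which agree again at the end of each slab.

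This reduces the error from $e^{-(\log\ell)^2}$ to $e^{-\ell}$, while the cost per unit time grows by only $O(1/\ell)$. Formula (1) gives the residual of the new scheme in executable form. We can therefore iterate, and the overheads are summable.

Several ingredients come from elsewhere:

- the spatial decomposition [2, 15] and linear combinations of unitaries [16];
- truncation to few insertions, repair of failures, and oblivious amplitude amplification [9, 10];
- coherent correction of a product formula [3, 8], with pipelined control bits [3];
- separate query rates for separate terms, as in the oracle algorithms of [11].

Concatenation with summable overheads is also familiar from fault tolerance [12].

## 2. Executable expansions

A residual of small norm is not enough, because we must execute it with a small coefficient. This section defines a measure of size that guarantees this.

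An *abstract circuit* may use arbitrary one- and two-qubit gates, with no geometric restriction. A *block of size $S\ge1$* is an operator $\langle0|A|0\rangle$, where $A$ is an abstract circuit with at most $S$ gates and $|0\rangle$ is the zero state of its ancillas. We use three standard facts.

- A contraction on $O(1)$ qubits is a block of size $O(1)$, by unitary dilation.
- Sizes add under products, using fresh ancillas. Adding a control costs a constant factor.
- A convex combination of blocks of sizes $S_i$ is a block of size $O(\sum S_i)$. Prepare a one-hot register whose amplitudes are the square roots of the coefficients, apply the controlled circuits, and undo the preparation.

Let $a\ge2$ be a constant, to be fixed in the proof of Lemma 5, and put $\omega_j=\exp(2^j-1)$. The *weight of $X$ at size $S$* is
$$\|X\|_S=\inf\Big\{\sum_{j\ge0}\alpha_j\omega_j:\ X=\sum_{j\ge0}\alpha_jB_j,\ \alpha_j\ge0,\ B_j\text{ a block of size }S2^{aj}\Big\}.$$
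We call $j$ the *grade*. We have $\|X\|\le\|X\|_S$, and a block of size $S$ has weight at most 1. The weight does not increase if we enlarge $S$, take adjoints, or compress a register by $\langle0|\cdot|0\rangle$.

**Lemma 3.** There is a constant $C$ with the following properties.

(i) $\|X_1+\dots+X_m\|_{CmS}\le\sum_i\|X_i\|_S$.

(ii) Let
$$X=\sum_{p\ge0}w_p\langle0|A_{p,0}X_1A_{p,1}\cdots X_mA_{p,m}|0\rangle,$$
where $w_p\ge0$, each $A_{p,i}$ is an abstract circuit of size at most $S(p+1)^{a-1}$, and the $X_i$ do not act on the ancillas. Then
$$\|X\|_{Cm^2S}\le\Big(\sum_pw_pe^{2p}\Big)\prod_i\|X_i\|_S.$$
In particular, $\|X_1\cdots X_m\|_{Cm^2S}\le\prod_i\|X_i\|_S$.

(iii) If $\|X\|_S<\eta$ and $\ell\ge1$, then $X=\eta B+X'$, where $B$ is a block of size $CS(2\ell)^a$ and $\|X'\|_{S(4\ell)^a}\le\eta e^{-\ell}$.

(iv) For a block $B$ of size $S$ and $\ell\ge1$, there is a block $B'$ of a Clifford+T circuit of size $CS\ell^4$ with $\|B-B'\|_{CS^2}\le CSe^{-\ell}$. The same holds for unitary circuits, up to a global phase. No phase is needed if all gates have determinant 1.

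*Proof.* (i) Combine the blocks of each grade into one convex combination.

(ii) Give $p$ the grade $j_0=\lceil\log_2(p+1)\rceil$, so that $\omega_{j_0}\le e^{2p}$. Expand each $X_i$ in grades $j_i$. Group the terms by $j=\max(j_0,\dots,j_m)$ and by the first index attaining this maximum.

Within a group, $p,j_1,\dots,j_m$ range independently. The sum of the group is therefore its total coefficient times one block, in which independent one-hot registers select these indices. There are at most $2^j$ values of $p$, and $\sum_{j'\le j}2^{aj'}\le2\cdot2^{aj}$. So this block has size $O(mS2^{aj})$. Combine the $m+1$ groups for each $j$, and use $\omega_j\le\prod_{i=0}^m\omega_{j_i}$.

(iii) Choose $J$ with $\ell\le2^J<2\ell$, and take an expansion of weight less than $\eta$. The grades $j\le J$, padded with the zero block, give $\eta B$. Give each remaining term the new grade $j-J-1$. For $j>J$ we have $\omega_{j-J-1}\le e^{-2^J}\omega_j$.

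(iv) Normalize the gates to have determinant 1. For a block, restore the overall phase by a $z$-rotation on an extra ancilla. By the Solovay–Kitaev theorem [13], each gate is within $e^{-\ell}$ of a Clifford+T word of length $O(\ell^4)$ on the same qubits. Such a word is a single abstract gate, and the difference is $e^{-\ell}$ times a contraction on at most two qubits. Apply (1) with $P=I$, then (i). ∎

**Lemma 4.** Let $H'$ be a sum of $J$ Hermitian contractions, each on $O(1)$ qubits. For real $t$ and $m\ge1$, there is $S=(J+|t|+m)^{O(1)}$ with
$$\|e^{-itH'}\|_S\le1+1/m,\qquad\|e^{-itH'}-I\|_S=O(J|t|).$$

*Proof.* Put $u=t/N$ and $x=J|u|$, where $N=\lceil C'm(1+J|t|)^2\rceil$ and $C'$ is large. The operator $(H'/J)^p$ is a block of size $O(Jp)$. By Lemma 3(ii), $e^{-iuH'}-I+iuH'$ has weight at most $\sum_{p\ge2}(e^2x)^p/p!=O(x^2)$.

Let $F=\prod_j(I+d_j)$ be the product of the time-$u$ exponentials of the individual terms. Then
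$$F-I-\sum_jd_j=\sum_{j<k}d_jd_k\prod_{l>k}(I+d_l).$$
Each $d_j$ has norm at most $|u|$ and is within $u^2$ of its linear Taylor term. Hence $F-I+iuH'$ also has weight $O(x^2)$.

Since $F$ is a circuit, $e^{-iuH'}$ has weight at most $1+O(x^2)$. Also $e^{-iuH'}-I$ has weight $O(x)$. Take the $N$th power for the first claim, and telescope for the second. ∎

## 3. Cutting the lattice

For a box $\Lambda$, let $H_\Lambda$ be the sum of the terms whose cubes lie in $\Lambda$. We need the decomposition of [2] with its error bounded in weight. Put $\kappa=\lceil2e^23^D\rceil$.

**Lemma 5.** Let $r\ge\max(3,\kappa|t|)$ and $L\ge4r$ be integers, and let all sides of $\Lambda$ be at least $L$. There is a product $Z$ of $3^D$ layers such that:

- each layer is a product of operators $e^{\pm itH_Q}$ over disjoint boxes $Q\subseteq\Lambda$ with sides in $[r,2L]$;
- the boxes of all layers have total volume at most $(1+4r/L)^D|\Lambda|$;
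- $\|Z-e^{-itH_\Lambda}\|_S\le Se^{-r}$ for some $S=|\Lambda|^{O(1)}$.

*Proof.* We may assume $t>0$, replacing $H$ by $-H$ if necessary. It suffices to cut in one direction, with three layers and volume factor $1+4r/L$. We then cut the resulting boxes in the next direction, and so on, adding the errors by (1) and Lemmas 3 and 4.

*The decomposition.* Cut one side into intervals with lengths in $[L,2L)$. The *seam* of a cut consists of the $r$ lattice planes on each side of it. Let $h$ be the sum of the terms crossing a cut, and $g$ the sum of those crossing the boundary of a seam. Put $H_0=H_\Lambda-g-h$ and
$$Z(t)=e^{-it(H_0+g)}e^{itH_0}e^{-it(H_0+h)}.$$
The terms outside the seams cancel between the last two factors. The three layers are thus the pieces between cuts, the half-seams, and the seams. They have the required sides and volume.

*The remainder.* Write $A(s)=e^{-isH_0}Ae^{isH_0}$ for a sum $A$ of terms of $H$, and let $\Gamma(s)=e^{-is(H_0+g)}e^{isH_0}$. Differentiation gives
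$$Z'+iH_\Lambda Z=-i(\Gamma h\Gamma^\dagger-h)Z,\qquad(\Gamma h\Gamma^\dagger)'=-i\Gamma[g(s),h]\Gamma^\dagger.$$
Therefore
$$Z(t)-e^{-itH_\Lambda}=-\int_{t>s_1>s_2>0}e^{-i(t-s_1)H_\Lambda}\,\Gamma(s_2)[g(s_2),h]\Gamma(s_2)^\dagger Z(s_1)\,ds_2\,ds_1. \tag{2}$$

Let $H^x$ be the sum of the terms $h_y$ of $H_0$ whose cubes meet the cube of $h_x$. There are at most $3^D$ of them. Put $\Gamma_x(s)=e^{-isH_0}e^{is(H_0-H^x)}$. Then
$$h_x(s)=\Gamma_xh_x\Gamma_x^\dagger,\qquad(\Gamma_x^\dagger h\Gamma_x)'=i\Gamma_x^\dagger[H^x(s),h]\Gamma_x.$$
So whenever $[h_x,h]=0$,
$$[h_x(s),h]=i\sum_y\int_0^s\Gamma_x(s)\Big[h_x,\ \Gamma_x(s')^\dagger[h_y(s'),h]\Gamma_x(s')\Big]\Gamma_x(s)^\dagger\,ds'. \tag{3}$$

Each application of (3) moves the cube by at most one lattice plane. Starting from a term of $g$, we may therefore apply (3) $r-2$ times in (2). Expanding the commutators gives
$$Z(t)-e^{-itH_\Lambda}=2|\Lambda|^2(2\cdot3^D)^{r-2}\,\frac{t^r}{r!}\;e^{-itH_\Lambda}\;\mathbb E[\mathcal W]. \tag{4}$$
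The expectation is over uniform choices of two sites (indexing terms of $g$ and $h$), $r-2$ steps in $\{-1,0,1\}^D$, $r-1$ commutator orders, and $r$ independent times in $[0,t]$, which are then sorted. A choice that names an absent term contributes zero.

After padding with identities, the word $\mathcal W$ is a power of $i$ times an alternating product of $m=O(r)$ local terms and $m$ exponentials $e^{\pm isH'}$. Here $s$ is one of the $r$ times, and $H'$ belongs to a fixed list of $O(|\Lambda|)$ partial sums of $H_\Lambda$.

The scalar in (4) is at most $|\Lambda|^2(2e3^Dt/r)^r\le|\Lambda|^2e^{-r}$. It remains to show that $\mathbb E[\mathcal W]$ has weight $O(1)$.

*Removing the continuous variables.* Put $u=t/\lceil m|\Lambda|t\rceil$. Write each unsorted time as $u(j+\xi)$, with $j$ a uniform integer in $[0,t/u)$ and $\xi$ uniform in $[0,1]$. Expand each exponential as
$$e^{\pm iujH'}\sum_k\xi^k(\pm iuH')^k/k!.$$
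By the multinomial formula, the part of total order $p$ is $w_p=(mu|\Lambda|)^p/p!\le1/p!$ times an average over $p$ independent insertions. Each insertion chooses one of the $m$ exponentials, a site $x\in\Lambda$, and a fresh uniform $\xi'\in[0,1]$. It inserts $\pm ih_x$ if $h_x$ occurs in that $H'$ and $\xi'<\xi$. Otherwise it inserts zero.

The word now depends on the $r+p$ real variables only through their relative order, which is a uniform permutation. So the average is over polynomially many independent uniform integers with polynomial ranges, where "polynomial" means in $|\Lambda|$ and $p$. A Boolean circuit of polynomial size computes the letters of the word from these integers.

All the remaining exponentials $e^{-it_zH_z}$, with $t_z=\pm uj$, are instances of the single operator
$$Y=\exp\Big(-i\sum_z|1\rangle\langle1|_z\otimes t_zH_z\Big),$$
which has a one-hot selector register. By Lemma 4, $Y$ has weight at most $1+1/m$ at size $|\Lambda|^{O(1)}$.

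Prepare the integers in uniform superposition, apply the letters reversibly, and undo the preparation. After compressing the selector, this writes $\mathbb E[\mathcal W]$ in the form of Lemma 3(ii), with $X_i=Y$ and circuits of size $|\Lambda|^{O(1)}(p+1)^{a_0}$. The exponent $a_0\ge1$ does not depend on $a$, and **we fix $a=a_0+1$**. The weight is at most $e\sum_pe^{2p}/p!=O(1)$. ∎

## 4. The hierarchy of schemes

Besides its data, each site has a *switch* qubit, a *memory* qubit, a *work* qubit, and $O(1)$ scratch qubits. The memory and work qubits at $x$ have *level* $k\ge1$ if $x_1\equiv2^{k-1}\pmod{2^k}$.

A **level-$k$ step** on a box is a local circuit on that box, together with a unitary $v$ on the data and the memory of levels at most $k$, with the following exact property. Suppose that all switches equal $\sigma\in\{0,1\}$, and that the scratch qubits and the work qubits of levels at most $k$ are zero. Then the circuit applies $v^\sigma$ and leaves every other qubit unchanged.

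No assumption is made on the state of the memory. The *residual* of the step for a target $u$ is $(u-v)P$, where $P$ projects the box's memory of levels at most $k$ onto zero.

Let $\ell_0\ge\ell_*$, let $\ell_{k+1}=\exp\sqrt{\ell_k}$, and let $0<\delta\le e^{-\ell_0}$.

**Proposition 6.** There are constants $c_1,c_2,C,\ell_*$ such that the following holds in each of two versions. There are positive integers $\nu_k\le b_k\le\ell_k^{c_2}$, independent of $\delta$ and $H$, such that every box $\Lambda$ with sides at least $b_k$ has a level-$k$ step with
$$\big\|(e^{-i\nu_k\delta H_\Lambda}-v)P\big\|_{|\Lambda|^{c_1}}\le|\Lambda|^{c_1}e^{-\ell_k}. \tag{5}$$
With $\gamma_0=0$, this step has

- **(a)** at most $\gamma_k\nu_k|\Lambda|$ gates, where $1+\gamma_{k+1}=(1+C/\ell_{k+1})(1+\gamma_k)$; or
- **(b)** depth at most $\gamma_k\nu_k$, where $\gamma_{k+1}=C(1+\gamma_k)$.

Applied to $-H$, the proposition also gives backward steps.

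**Proof of Theorem 1.** Start from $\ell=C'\mu$, with $C'$ large. Apply $x\mapsto(\log x)^2$ as long as the result is at least $\ell_*$. Read backwards, this gives a sequence $\ell_0,\dots,\ell_k=\ell$ with $k=O(\log^*\mu)$ and $\ell_0<\exp\sqrt{\ell_*}=O(1)$.

Put $m=\lceil Te^{\ell_0}/\nu_k\rceil$ and $\delta=T/(m\nu_k)$. If the side of the lattice is less than $b_k$, pad it to that length with idle sites. Turn the switches on, apply the level-$k$ step $m$ times, and turn them off. By (1) and (5), the error is at most
$$O(T)\,(n+\ell^{c_2D})^{c_1}e^{-\ell},$$
which is at most $\varepsilon$ for large $C'$.

We have $m\nu_k=O(T+\ell^{c_2})$. In version (a), $\gamma_k=O(1)$ because $\sum_j1/\ell_j=O(1)$. In version (b), $\gamma_k\le 2^{O(k)}$. ∎

## 5. Proof of Proposition 6

For $k=0$, take $\nu_0=1$, $b_0=2$ and the empty circuit. Lemma 4 gives (5).

Assume the proposition at level $k$, and put
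$$\ell=\ell_{k+1},\qquad K=\lceil\ell\rceil,\qquad\tau=\nu_k\delta,\qquad\eta=e^{-\ell_k/2}=\ell^{-(\log\ell)/2}.$$
The constants will be chosen in the order $c_1,c_2,C,\ell_*$. For large $\ell_*$, the numbers $\nu_k$, $b_k$, $\gamma_k$ and $2^{k+1}$ are all at most $\ell$.

### 5.1 Parameters

Choose the following in order.

- Let $S_1=K^{C_1}$, where the integer $C_1$ is large in terms of $c_1$.
- Let $w=S_1^{C_2}$ and $S_2=w^{C_3}$, for large integer constants $C_2,C_3$.
- Let $R=2^\beta-1$ with $K^2S_2\le R\le2K^2S_2$, and let $N=K^2R$.
- In (a), let $M=K^6$ and $\theta=\pi/(4K^3)$. In (b), let $M=1$ and $\theta=\pi/3$.
- Let $\nu_{k+1}=MN\nu_k$ and $r=\kappa\nu_{k+1}$.
- In (a), let $b_{k+1}=Kr$. In (b), let $b_{k+1}=4r$.

All these integers are at most $b_{k+1}$. Moreover $b_{k+1}\le\ell^{c_2}$ for some $c_2$ depending only on $c_1$.

Fix a box $\Lambda$ with sides at least $b_{k+1}$. Write $X\approx Y$ if $\|X-Y\|_S\le Se^{-\ell}$ for some $S=|\Lambda|^{O(1)}$, **with an exponent independent of $c_1$ and $k$**.

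Every parameter above is at most $|\Lambda|$. Hence all circuit sizes below, and the numbers of terms in all sums and products, are $|\Lambda|^{O(1)}$ in this sense. By Lemma 4, a product of that many exact evolutions, possibly controlled, has weight $O(1)$.

It follows that $\approx$ is preserved by such sums, and by multiplication with such circuits and evolutions. We nest Lemma 3 only a bounded number of times. At the end we take $c_1$ to be at least the resulting exponent, so the choice of constants is not circular.

Apply Lemma 5 to $\Lambda$ with time $MN\tau$, this $r$, and $L=b_{k+1}$. By (1), it suffices to construct, on each resulting box $Q$, a level-$(k+1)$ step whose residual is $\approx0$. This reduction multiplies the gate count per site by $(1+4/K)^D$ in (a), and the depth by $3^D$ in (b).

Fix such a box $Q$. Its sides lie in $[r,2b_{k+1}]$. Up to the sign of $H$, its target is $U^M$, where
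$$U=e^{-iN\tau H_Q}.$$

### 5.2 The two components

Apply Lemma 5 to $Q$ with time $\tau$, using $\kappa K$ and $\kappa K^2$ in place of $r$ and $L$. Call the resulting boxes *patches*, their evolutions $u_i$, and the whole sequence of $3^D$ layers a *period*. The patches have sides at least $b_k$ and total volume at most $(1+4/K)^D|Q|$.

By induction, patch $i$ has a level-$k$ step with unitary $v_i$ and projector $P_i$. Its residual has weight at most $\ell^{O(c_1)}e^{-\ell_k}<\eta$ at size $\ell^{O(c_1)}$. Lemma 3(iii) and (iv) give a block $B_i$ of a Clifford+T circuit with
$$(v_i+\eta B_i)P_i\approx u_iP_i. \tag{6}$$
We choose $C_1$ so that $S_1$ bounds the patch diameters and all sizes in these two applications of Lemma 3.

A *slab* consists of $N$ periods. A *position* is a pair (period, patch). The number $G$ of positions is at most a fixed power of $\ell$. So for large $\ell_*$,
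$$G\eta\le e^{-2},\qquad e^{G\eta}\cos\theta\le1.$$

Form the time-ordered product over all positions,
$$F(z)=\prod(v_i+zB_i)=\sum_Az^{|A|}W_A.$$
Here $A$ ranges over sets of positions, and $W_A$ uses $B_i$ at the positions in $A$ and $v_i$ elsewhere.

For $|z|\le1/G$, every partial product has weight at most $e$. Let $P'$ project the memory of levels at most $k$ in $Q$ onto zero. Then (1), (6) and Lemma 5 give $F(\eta)P'\approx UP'$.

The polynomial $F$ has degree at most $G$. Averaging $z^{-j}F(z)$ over $G+1$ equally spaced points of $|z|=1/G$ shows that its $j$th coefficient has weight at most $eG^j$. The terms of $F(\eta)$ of degree above $K$ thus have total weight at most $e^{-\ell}$. Hence
$$\sum_{|A|\le K}\eta^{|A|}W_AP'\approx UP'. \tag{7}$$

### 5.3 Local control

Partition $Q$ into a grid of *cells* with sides in $[w,2w)$. Each cell has at least $\lfloor w/\ell\rfloor$ memory qubits of level $k+1$, and as many work qubits. For large $C_2$, this is room for the $K^{O(1)}S_1$ qubits needed below. Choose one cell as the *root*, and assign each patch to a cell that it meets.

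Reversible Boolean logic and controlled Clifford+T gates have exact Clifford+T implementations that restore their ancillas. We use them in three kinds of operation.

*Cell operations.* Each cell runs a circuit of size $w^{O(1)}$ on its own and its neighbouring cells. Colour the cells with $3^D$ colours, treat the colours in turn, and route qubits by swaps. For large $C_3$, this takes depth at most $S_2$ and $O(S_2|Q|)$ gates.

*Broadcasts.* Copy $O(K^2)$ bits from the root to work qubits in every cell. Use a spanning tree of cells of height $O(b_{k+1}/w)$. One hop takes depth $O(w)$, and successive bits follow one hop apart.

*Zero tests.* Flip a root qubit, or apply a sign, according to whether a specified set of memory qubits is all zero. Each cell tests its own qubits with a counter. The results are combined along the tree, used, and uncomputed.

A broadcast or a zero test takes $O(S_2|Q|)$ gates and depth $O(b_{k+1}+S_2)$.

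The new step begins by clearing the switches, which all equal $\sigma$, with CNOTs along a spanning tree of sites. It keeps one copy of $\sigma$ in a root work qubit, and reverses this procedure at the end. This takes $O(|Q|)$ gates and depth $O(b_{k+1})$.

In version (a), set aside $K^6+K^5$ root memory qubits as a *record*. From now on, $P$ projects all memory of levels at most $k+1$ in $Q$, except the record, onto zero.

### 5.4 One multiadaptive slab

We construct a circuit $W$, controlled by an *enable* bit at the root, such that
$$PWP\approx\cos\theta\;UP. \tag{8}$$

**The label.** The root prepares a label in its memory, with amplitudes equal to the square roots of the following probabilities. The label contains $K$ independent uniform positions and a number $j$. Each $j\in\{0,\dots,K\}$ has probability $\cos\theta\,(G\eta)^j/j!$, and a dummy value takes the remaining probability.

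If $j\in\{0,\dots,K\}$ and the first $j$ positions are distinct, they form the set $A$. Every other bit string in the label register is called *void*.

For large $\ell_*$, the label has at most $K^2$ bits. It has an exact abstract preparation of size $K^{O(1)}$. We compile this by Lemma 3(iv), which does not affect (8).

The circuit $W$ prepares the label, broadcasts it together with the enable bit, and runs the timetable below. It then exactly reverses the broadcast and the preparation. If the enable bit is 0, the timetable is idle, so $W$ is exactly the identity. If the enable bit is 1 and the label is void, the timetable is idle and the root flips a spare memory qubit.

**The timetable.** Call a period *marked* if it contains a position of $A$. There are $K^2+K$ rounds, each with two parts.

1. *Fast part.* Let $d$ be the number of consecutive unmarked periods that come next in the slab, capped at $R$. The circuit contains $\beta$ bursts of $1,2,4,\dots,2^{\beta-1}$ periods of level-$k$ steps. During each burst, all switches are set to the corresponding binary digit of $d$. All unmarked periods are identical, so this executes exactly the next $d$ periods.

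2. *Slow part.* If the next period is marked, execute it layer by layer. Switch on the patches whose positions are not in $A$, and run the level-$k$ steps. At the positions in $A$, run the circuits for $B_i$ instead. For their ancillas, each cell has $K$ separate banks of memory, one for each label entry. If no marked period comes next, this part is idle.

Each cell computes its instructions from its copy of the label, with $K^{O(1)}$ gates per instruction, and then uncomputes them. Setting the switches and applying one layer of controlled $B_i$ are therefore cell operations.

The switches on a patch agree for every label, whatever the state of the memory. So the level-$k$ steps behave as specified, and all switch, work and scratch qubits are restored exactly.

Until the slab is finished, each round completes either $R$ unmarked periods or a marked one. At most $K$ periods are marked, and $N=K^2R$. Hence **every branch has finished after $K^2+K$ rounds**.

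Void labels contribute zero to $PWP$. With the exact preparation, each set $A$ has total probability $\cos\theta\,\eta^{|A|}$, and compressing the banks gives $W_A$. Thus (8) follows from (7).

**Cost.** The circuit $W$ contains $(K^2+K)(R+1)=(1+O(1/K))N$ periods of level-$k$ steps. These steps are used unchanged: they are controlled only through their switches, so their gate count is not multiplied.

Since $\beta\le K$, there are $O(K^3)$ cell operations, and $K^3S_2\le N/K$. In the two versions, respectively,
$$\mathrm{gates}(W)\le\big((1+O(1/K))\gamma_k+O(1/K)\big)N\nu_k|Q|, \tag{9}$$
$$\mathrm{depth}(W)=O(\gamma_kN\nu_k+N+b_{k+1}). \tag{10}$$

### 5.5 Removing the factor $\cos\theta$: version (b)

Put $\mathcal R=2P-I$ and $\mathcal G=W\mathcal RW^\dagger\mathcal R$. Define
$$E_0=UP,\qquad E_1=(WP-\cos\theta\,E_0)/\sin\theta.$$
Since $1/\sin\theta=O(K^3)$, equation (8) gives $PE_1\approx0$. So $\mathcal RE_0=E_0$ and $\mathcal RE_1\approx-E_1$.

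The operator $W\mathcal RW^\dagger$ fixes $WP$. By the adjoint of (8), it also satisfies $W\mathcal RW^\dagger E_0\approx2\cos\theta\,WP-E_0$. Together these relations give
$$\mathcal GE_0\approx\cos2\theta\,E_0+\sin2\theta\,E_1,\qquad\mathcal GE_1\approx-\sin2\theta\,E_0+\cos2\theta\,E_1. \tag{11}$$

In version (b), $\theta=\pi/3$, so $-\mathcal GWP\approx UP$. We take $-\mathcal GW$ as the new step, with $\sigma$ enabling $W^{\pm1}$ and controlling the reflections and the sign. Since $b_{k+1}=4\kappa N\nu_k$, equation (10) gives depth $O((1+\gamma_k)\nu_{k+1})$. This proves (b).

### 5.6 Removing the factor $\cos\theta$: version (a)

A factor of three per level is too much for (a). We use individual time steps once more, now with slabs as the fast component and repairs as the slow one.

Put $\Omega=\mathcal G^{K^3}$. Since $2K^3\theta=\pi/2$, telescoping (11) gives $\Omega E_0\approx E_1$. Therefore
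$$PWP\approx\cos\theta\,UP,\qquad(I-P)WP\approx\sin\theta\,\Omega UP. \tag{12}$$
So a failed slab can be repaired by $\Omega^{-1}$.

Run $K^2+K$ rounds of $K^4$ slots each. Slot $j$ has its own record qubit $y_j$. A slot is *active* if fewer than $M$ earlier slots were active and no earlier slot of its round has record 1.

- An active slot applies $W$, and then flips $y_j$ on the range of $I-P$.
- An inactive slot applies to $y_j$ the real rotation taking $|0\rangle$ to $\cos\theta|0\rangle+\sin\theta|1\rangle$.
- At the end of a round, apply $\Omega^{-1}$ if an active slot of that round has record 1.

Finally, apply the inverse rotation to every record qubit.

The root computes each condition from earlier record qubits and uncomputes it after use. Nothing is measured. The rotations are compiled by Lemma 3(iv). Every operation is also conditioned on $\sigma=1$, through the enable bit in the case of $W^{\pm1}$. So the circuit is a level-$(k+1)$ step.

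**The residual.** For a partial record $y$, let $n(y)$ be the number of active slots so far. Let $p(y)\in\{0,1\}$ indicate a pending repair. Let $\alpha_y$ be the product of a factor $\cos\theta$ for each zero of $y$ and a factor $\sin\theta$ for each one. We compare the computation with
$$\Phi=\sum_y\alpha_y\,|y,0\rangle\langle0|\otimes\Omega^{p(y)}U^{n(y)}P.$$
This operator has weight $O(1)$, since it is a product of projectors, circuits and controlled exact evolutions.

An active slot always starts with $p(y)=0$. By (12), each slot therefore maps the current $\Phi$ to the next one up to $\approx0$. Each repair does so exactly. We sum these residuals, each multiplied by the rest of the circuit, as in (1). Before the final rotations, the computation on clean memory is then
$$\approx\Big(\sum_y|y\rangle\langle y|\otimes U^{n(y)}\Big)\big(|\chi(1)\rangle\langle0|\otimes P\big), \tag{13}$$
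where
$$|\chi(z)\rangle=(\cos\theta|0\rangle+z\sin\theta|1\rangle)^{\otimes(K^6+K^5)}.$$

Until $M$ slots have been active, each round either has $K^4$ active slots or contains a record 1. Hence $n(y)=M$ whenever $y$ has at most $K$ ones.

For $|z|=e$, the product vector $\chi(z)$ has norm at most $(1+e^2\theta^2)^{K^6}=O(1)$. So $|\chi(z)\rangle\langle0|$ has weight $O(1)$. Extracting coefficients as in §5.2, the part of $|\chi(1)\rangle\langle0|$ with exactly $j$ ones has weight $O(e^{-j})$. The part with more than $K$ ones is thus $\approx0$.

Consequently (13) is $\approx|\chi(1)\rangle\langle0|\otimes U^MP$. The final rotations turn this into $|0\rangle\langle0|\otimes U^MP$, up to $\approx0$. So the residual of the new step is $\approx0$, as required.

**Cost.** The number of copies of $W^{\pm1}$ is
$$(K^2+K)(K^4+2K^3)=(1+O(1/K))M.$$
The zero tests and root computations add $O(S_2|Q|)=O(N|Q|/K)$ gates per copy. By (9), the step has at most
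$$\big((1+O(1/K))\gamma_k+O(1/K)\big)\nu_{k+1}|Q|$$
gates. Including the factor $(1+4/K)^D$ from §5.1 gives the recurrence in (a). This proves Proposition 6, and hence Theorem 1. ∎

## 6. Proof of Theorem 2

Let $s=n^{1/D}$ and $d=\lfloor2T/\pi\rfloor$, so that $2\le d\le s$. On a chain of $d$ qubits, take
$$H_{\rm chain}=\frac{\pi}{4T}\sum_{j=1}^{d-1}\sqrt{j(d-j)}\,(X_jX_{j+1}+Y_jY_{j+1}),$$
where $X_j,Y_j$ are Pauli matrices. Each term has norm at most $1/2$.

By [14], $e^{-iTH_{\rm chain}}$ maps each computational basis state to its mirror image, up to a phase. Indeed, the chain consists of free fermions, and its one-particle evolution is a rotation by $\pi$ of a spin $(d-1)/2$.

Place $\lfloor s/d\rfloor$ aligned chains in each of $(s-1)^{D-1}$ parallel rows. Fix $j\le d/2$, and consider the hyperplane after the $j$th site of one aligned family of chains. Maximally entangle the $m=j(s-1)^{D-1}$ qubits of these chains that lie to its left with a reference, also kept on the left. Set all other qubits to zero.

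The exact evolution produces a maximally entangled state of Schmidt rank $2^m$ across the hyperplane. A circuit with $g$ gates across the hyperplane produces Schmidt rank at most $4^g$. Its output therefore has squared overlap at most $4^g/2^m$ with the target.

Error at most $1/2$ forces the squared overlap to be at least $(7/8)^2>1/2$. Hence $2g\ge m$. Each gate crosses at most one of these hyperplanes, so the number of gates is at least
$$\lfloor s/d\rfloor\,(s-1)^{D-1}\sum_{j\le d/2}\frac j2=\Omega(nT).$$

Finally, the last output bit of a chain must depend on its first input bit. So the depth is at least $d-1=\Omega(T)$. ∎
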